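# Versions of the age inequality and termination of flips in dimension five

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every sequence of flips of klt pairs with rational boundary terminates on compact complex varieties of dimension at most five. The varieties need not be algebraic, Kähler or $\mathbb Q$-factorial, and the adjoint divisor need not be pseudo-effective. The proof combines an age inequality for klt singularities with a topological count of divisors of small log discrepancy.

## 1. Introduction

A *variety* is a reduced and irreducible complex analytic space, unless we call it algebraic. Boundaries are effective $\mathbb Q$-divisors. We use the terminology of [KM] and [F3], and write $A(F)$ for the log discrepancy of a divisor $F$ over a pair.

We study the following central conjecture of the minimal model program (MMP).

**Conjecture 1.1 (Termination of flips).** There is no infinite sequence of flips of compact klt pairs.

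Gongyo and Matsumura [GM] obtained cases of the abundance conjecture by combining an extension theorem with a suitably chosen MMP. Their extension theorem holds on compact Kähler manifolds, while their semi-ampleness theorem assumes projectivity. Proofs of the conjectures that motivated them have since been announced: see [CP] for dlt extension, [O1] for abundance and [EM] for the hyperkähler SYZ conjecture. These results concern the end product of the MMP. They do not show that an arbitrary MMP stops.

For projective varieties, Conjecture 1.1 was proved for threefolds by Shokurov [S1] and Kawamata [Ka]. Cases in dimension four were settled in [KMM], [F1], [AHK] and [B], and for Kähler fourfolds in [DHP]. The closest earlier result is [O2], which proves termination for generalized log canonical pairs on $\mathbb Q$-factorial compact Kähler fourfolds. In higher dimensions, Hashizume [H] treats klt pairs of general type or with big boundary, and [T] treats projective terminal varieties of difficulty zero up to dimension six.

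Our main result passes to dimension five and removes the Kähler hypothesis.

**Theorem 1.2 (= Theorem 5.3).** *Let $(X,B)$ be a klt pair on a normal compact complex variety of dimension at most five. Then every sequence of $(K_X+B)$-flips is finite.*

In particular, every MMP for a compact Kähler klt fivefold terminates, whether or not it is uniruled (Corollary 5.4). The theorem also covers complete algebraic spaces, and sequences that start from a projective variety and leave the projective category.

The proof rests on two results that hold in every dimension. For an element $g\in\mathrm{GL}_n(\mathbb C)$ of finite order one has $\operatorname{age}(g)+\operatorname{age}(g^{-1})\le n$. The first result is a version of this for klt singularities.

**Theorem 1.3 (= Theorem 3.1).** *Let $X$ be a compact klt variety of dimension $n$, let $D$ be an effective $\mathbb Q$-Cartier Weil divisor, and let $u$ be a divisorial valuation. Then there are divisorial valuations $v,v'$, possibly trivial, with $A(v)+A(v')\le n$ and*
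$$(A(v),v(D))\equiv(A(u),u(D))\equiv-(A(v'),v'(D))\pmod{\mathbb Z^2}.$$

The second result, Theorem 4.1, says that along a sequence of flips the log discrepancies up to some $\tau>2$ stay near a finite set, apart from those of finitely many divisors. For $n\le5$, Theorem 1.3 shows that a log discrepancy with a large denominator would violate this. So the denominators are bounded. We then finish by Shokurov's method [S2], with Lemma 5.2 replacing the positivity of a Kähler class.

Several ideas come from elsewhere. The weighted count in Section 4 develops the difficulty of [S1] and [AHK]. Bounding indices along an MMP is the strategy of [HQZ]. In Section 3, the finite-dimensional model for maps follows Drinfeld [Dr], and the use of an MMP to move curves off exceptional divisors follows Xu [X]. We rely on two recent preprints, by Landi and by Xu, whose results are stated as Theorems 2.2 and 2.3.

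We do not prove Conjecture 1.1 in dimension six or more, and we do not treat log canonical pairs or real coefficients.

Section 2 contains preliminaries. Section 3 proves the age inequality, Section 4 the finiteness theorem, and Section 5 termination.

## 2. Preliminaries

**Definition 2.1 (Flips).** A *flip* of a compact klt pair $(X,B)$ is a diagram $X\to S\leftarrow X^+$ of small projective bimeromorphic morphisms of normal varieties. We require that $-(K_X+B)$ and $K_{X^+}+B^+$ are $\mathbb Q$-Cartier and ample over $S$, where $B^+$ is the strict transform, and that $X\to S$ is not an isomorphism.

The two exceptional loci, called the *flipping* and *flipped* loci, are the preimages of the same subset $\Sigma\subset S$. By the negativity lemma [KM, Lemma 3.38], log discrepancies do not decrease under a flip. They increase exactly for the divisors centred over $\Sigma$.

A *divisorial valuation* is $v=k\operatorname{ord}_F$ with $k\in\mathbb Z_{\ge0}$, and $A(v)=kA(F)$. Let $W\to X$ be a log resolution of a klt pair, with simple normal crossing (snc) divisor $\sum E_i$. Let $v^\flat$ be the monomial valuation with weights $v(E_i)$ along the stratum containing the centre of $v$. Then
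$$A(v^\flat)=\sum v(E_i)A(E_i),\qquad A(v)-A(v^\flat)\in\mathbb Z_{\ge0}.\tag{2.1}$$
The difference vanishes only if $v=v^\flat$. It is at least $c-h$ if the centre has codimension $c$ and lies on $h$ of the $E_i$. Only finitely many monomial valuations have log discrepancy below a given bound.

For a subvariety $Z\subsetneq X$, let $a(Z)$ be the least log discrepancy of a divisor with centre $Z$. Put $a(X)=0$ and $\operatorname{mld}(x)=a(\{x\})$. The computation on a log resolution in [Am] gives
$$\operatorname{mld}(x)=a(Z)+\dim Z\quad\text{for general }x\in Z.\tag{2.2}$$

**Theorem 2.2 (Landi [L]).** *On an algebraic klt pair, $\operatorname{mld}$ is lower semicontinuous on closed points.*

**Theorem 2.3 (Xu [X, Theorem 1.1]).** *A projective klt Fano variety contains a free rational curve in its smooth locus.*

We use two consequences of the MMP for projective analytic morphisms ([F3], [DHP]). On a klt pair, divisorial algebras $\bigoplus_k\mathcal O(kD)$ are locally finitely generated. A compact klt pair has a projective crepant *terminalization*, which extracts exactly the exceptional divisors with $A\le1$.

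The next lemma transfers numerical statements from algebraic to analytic germs.

**Lemma 2.4.** *Let $(X,B)$ be a klt germ at $x$, let $0\ne f\in\mathcal O_{X,x}$, and let $F$ be a divisor over $X$ with centre $Z\ni x$. There is a log resolution $(W,\sum E_i)$ of $B$, $\operatorname{div}f$ and the point $x$, with $E_1=F$, and there are algebraic data $(X',B',x',f',W',\sum E_i')$ of the same kind and dimension, such that:*

1. *$A(E_i)=A(E_i')$ and $\operatorname{ord}_{E_i}f=\operatorname{ord}_{E_i'}f'$, and $B'=0$ if $B=0$;*
2. *the fibres over $x$ and $x'$ are isomorphic, compatibly with the $E_i$ and $E_i'$;*
3. *the centre of $E_1'$ has dimension at most $\dim Z$.*

*Proof.* Since $X$ is Cohen–Macaulay, $\mathcal O_{X,x}$ is finite and free over some $\mathcal O=\mathbb C\{x_1,\dots,x_n\}$. Write a generator of $\mathcal O_X(m(K_X+B))$ as $(f_1/f_2)(dx_1\wedge\dots\wedge dx_n)^m$. Choose $W\subset\mathbb P^r_{\mathcal O}$ so that $\sum E_i$ also contains the zeros of $f_1f_2$ and the ramification divisor over $\mathbb C^n$. Let $\Gamma\subset X$ be the image of the exceptional locus.

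The following data and properties descend to a finitely generated $\mathbb C[x_1,\dots,x_n]$-subalgebra $\mathcal R\subset\mathcal O$:

- the free algebra, the functions $f,f_1,f_2$, and the morphism $W\to X$;
- local presentations of $W$ by $r$ equations, and of each $E_i$ by one more;
- the expressions through the $E_i$ of the divisors of $f,f_1,f_2$, of the relative Jacobian determinant, of the ideal $(x_1,\dots,x_n)$ and of the preimage of $\Gamma$;
- the fact that $W\to X$ is an isomorphism off $\Gamma$;
- the fact that $\Gamma$ is cut down to $x$ by $n-2$ functions, and the image of $E_1$ by $\dim Z$ functions.

By Artin approximation [Ar], there is a homomorphism from $\mathcal R$ to the algebraic power series that agrees with the inclusion modulo $(x_1,\dots,x_n)^2$. Pull everything back along it.

The special fibre and the differentials of the local equations along it are unchanged. Hence $W'$ is smooth, $\sum E_i'$ is snc, and (2) holds. The germ $X'$ is Cohen–Macaulay and is smooth off a subset of codimension two, so it is normal. The form $(f_1'/f_2')(dx_1\wedge\dots\wedge dx_n)^m$ has divisor $m\sum(A(E_i)-1)E_i'$ on $W'$. This defines $B'$ and gives (1). The last item of the list gives (3). ∎

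**Corollary 2.5.** *On a compact klt pair, $\operatorname{mld}(x)\le a(Z)+\dim Z$ for every subvariety $Z$ and every $x\in Z$. Hence $a(Z)\le\operatorname{codim}Z$, and each set $\{\operatorname{mld}\le c\}$ is a closed analytic subset.*

*Proof.* Apply Lemma 2.4 to a divisor computing $a(Z)$, or to any divisor if $Z=X$. By (2.1), $\operatorname{mld}(x)$ is the least $A(E_i)$ among the components of the fibre, so it equals $\operatorname{mld}(x')$. Theorem 2.2 and (2.2) on $X'$ give the inequality. The other statements follow from (2.2) and Noetherian induction. ∎

## 3. A version of the age inequality

**Theorem 3.1.** *Let $X$ be a compact klt variety of dimension $n$, let $D$ be an effective $\mathbb Q$-Cartier Weil divisor, and let $u=k\operatorname{ord}_F$. Then there are divisorial valuations $v,v'$ with $A(v)+A(v')\le n$ and*
$$(A(v),v(D))\equiv(A(u),u(D))\equiv-(A(v'),v'(D))\pmod{\mathbb Z^2}.$$

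*Proof.* We degenerate an annulus in the smooth locus of $X$ into two arcs, which give $v$ and $v'$. The inequality expresses that this degeneration has codimension one.

We may assume $(A(u),u(D))\notin\mathbb Z^2$, since otherwise the trivial valuations work.

We may also replace $X$ by an affine algebraic variety. Indeed, apply Lemma 2.4 at a point of the centre of $F$, with $f$ an equation of a multiple of $D$. Shrink $X'$ until every stratum meets the fibre over $x'$. By (2.1), the conclusion is preserved when $v,v'$ are replaced by $v^\flat,v'^\flat$. So a solution on $X'$ gives a monomial solution on $W'$, then on $W$, and then on a global log resolution of $(X,D)$.

**Step 1 (A finite-dimensional model).** Shrink $X$ so that multiples of $K_X$ and $D$ are principal. Choose a finite map $\pi\colon X\to\mathbb A^n$, with ramification divisor $R$. Write $X$ as the normalization of a hypersurface $P(x,y)=0$, with $P$ monic in $y$, and put $g=\partial P/\partial y$.

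After multiplying $y$ by a polynomial in $x$, we may assume that $\{g=0\}$ contains $D$ and the centre of $F$. It always contains $R$ and $\operatorname{Sing}X$. Take a log resolution $W\to X$ of $\operatorname{div}g$ that contains $F$ and is an isomorphism over $\{g\neq0\}$. Put
$$\widetilde A(v)=A(v)+v(R).$$
This is the log discrepancy of the form $dx_1\wedge\dots\wedge dx_n$, so it is an integer.

Let $C_\sigma=\{ab=\sigma\}\subset\mathbb A^2$. Fix integers $N\gg\ell_0>0$. Let $\mathcal P$ be the span of $1,a^i,b^i$ for $i\le N\ell_0$. It surjects onto the ring of functions of any subscheme of $C_\sigma$ of length at most $N\ell_0$.

For $\ell\le\ell_0$, let $\mathcal S_\ell$ be the scheme of finite type that parametrizes $(\sigma,Q,x,y)$, where

- $Q$ is an effective Cartier divisor of length $\ell$ on $C_\sigma$;
- $x\in\mathcal P^n$ and $y\in\mathcal P$;
- $g(x,y)$ generates the ideal $I_Q$ along $Q$, and $P(x,y)\in I_Q^3$.

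By Hensel's lemma, in the completion along $Q$ there is a unique $y^*\equiv y\bmod I_Q^2$ with $P(x,y^*)=0$. Thus a point of $\mathcal S_\ell$ gives an arc on $X$ at each point of $Q$, and two arcs if that point is the node.

The same applies to a $\mathbb C[[s]]$-point of $\mathcal S_\ell$. If $\sigma(s)\ne0$, the completed total space is normal and therefore maps to $X$. If $\sigma(s)=0$, each of its branches maps to $X$. Since $R$ and $D$ lie in $\{g=0\}$, we obtain the following.

**(Conservation.)** The order of $R$, or of $D$, at a point of the special divisor $Q$ is the sum of its orders at the points of the generic divisor that specialize to it. At the node we add the orders on the two branches. If $\sigma(s)=0$, the statement holds on each branch separately.

**Step 2 (Strata and their dimensions).** The *type* of an arc consists of its contact orders with the components of the snc divisor on $W$, together with the open stratum containing its centre. We identify a type with the corresponding monomial valuation. Only finitely many types occur in $\mathcal S_\ell$.

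The $N$-jets on $W$ of type $w$ form an irreducible set of codimension $\sum w(E_i)$. Let $j$ be their order along the Jacobian of $W\to\mathbb A^n$. By Hensel's lemma, as in [DL, Lemma 3.4], the map to $N$-jets of $\mathbb A^n$ has $j$-dimensional fibres on this set. Moreover, every arc extending a jet in the image lifts to an arc of type $w$, congruent to the given jet modulo $t^{N-j}$. In particular, the image has codimension $\widetilde A(w)$.

Consider the *stratum* of $\{\sigma\ne0\}\subset\mathcal S_\ell$ on which $Q$ has $h$ points, of types $w_1,\dots,w_h$. It is irreducible: choose $\sigma$, the points and the jets on $W$, and then interpolate $x$ and $y$ linearly. Given $\sigma$, $Q$ and $x$, there are finitely many possibilities for $y$ modulo $I_Q^2$. Hence the stratum has dimension
$$1+c_\ell-\sum_{i=1}^h(\widetilde A(w_i)-1),\qquad c_\ell=(n+1)\dim\mathcal P-2\ell.$$

Call a stratum *clean* if each $w_i$ is a transversal contact with a single non-exceptional component. A clean stratum has dimension
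$$1+c_\ell-\rho,\qquad\rho=\sum w_i(R).\tag{3.1}$$

Next consider the points with $\sigma=0$ for which $Q$ is supported at the node and the two arcs have types $v,v'$. On $C_0$, the space $\mathcal P^n$ has codimension $n$ in the space of pairs of polynomial maps on the two branches. Again $x$ determines $Q$ and $y\bmod I_Q^2$ up to finitely many choices. So this set has dimension at most
$$c_\ell+n-\widetilde A(v)-\widetilde A(v').\tag{3.2}$$

We shall use the following consequence of interpolation. Suppose that one arc of a point $z\in\mathcal S_\ell$ with $\sigma\ne0$ is the restriction to $s=0$ of a map $\Phi\colon\operatorname{Spec}\mathbb C[[s,t]]\to X$. Deform $x$ and $y$ so that they agree with $\Phi$ modulo $(g\circ\Phi)^N$ and $(g\circ\Phi)^2$ respectively, keeping the jets at the other points. This shows that $z$ lies in the closure of the stratum in which the given arc is replaced by the arcs on the generic fibre of $\Phi$.

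**Step 3 (Removing exceptional contacts).** We claim that, for some $M_F>0$, a stratum with a single point, of type $M\operatorname{ord}_F$ with $M_F\mid M$, lies in the closure of the clean strata. The integer $M_F$ will depend only on $W$.

Let $E_1,\dots,E_q$ be the exceptional divisors of $W\to X$. Run a $(K_W+\sum E_j)$-MMP over $X$ with scaling. Since $X$ is klt, it contracts all the $E_j$ [F2, Theorem 2.3]. Number them in the order of contraction.

By descending induction on $j$ we find integers $M_j$ with the following property. A stratum lies in the closure of the clean strata if each of its types is a multiple of $M_l\operatorname{ord}_{E_l}$ for some $l\ge j$, or a multiple of a non-exceptional component.

A contact with a single component can be split on $W$ into smaller contacts. This starts the induction. It also reduces the inductive step to removing one contact of order $M_j$ with $E=E_j$. Since strata are irreducible, we may assume that this arc $\gamma$ is centred at a general point of $E$.

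Let $Y\to Y'$ be the step that contracts $E$, and put $E'=\sum_{l>j}E_l$. Choose a common multiple $M'$ of the $M_l$, $l>j$, so large that
$$-\bigl(K_Y+E+(1-1/M')E'\bigr)$$
is ample over $Y'$. Outside a subset of codimension three, let $\mathcal Y$ be the smooth orbifold obtained from the canonical orbifold of $Y$ by taking the $M'$-th root along $E'$. By the classification of dlt surface germs, we may assume that the preimage $\mathcal E$ of $E$ is smooth.

We shrink $\mathcal Y$ so that, off $E$, the map $Y\dashrightarrow W$ is an open immersion and the snc divisor is smooth. This removes from $\mathcal E$ only a subset of codimension two in $\mathcal E$.

Let $G$ be a general fibre of the contraction of $E$, and let $\mathcal G\subset\mathcal E$ be the corresponding orbifold. By adjunction, $\mathcal G$ is in codimension one the orbifold of a klt log Fano pair $(G,\Delta_G)$ with standard coefficients. Put
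$$\mathcal A=\bigoplus_{i\ge0}H^0\bigl(G,\lfloor -i(K_G+\Delta_G)\rfloor\bigr).$$
The cone $\operatorname{Spec}\mathcal A$ is klt, with canonical module $\mathcal A(-1)$ (see [W]). So $\operatorname{Proj}\mathcal A[z]$, with $\deg z=1$, is a klt Fano variety. Outside a subset of codimension two, it is the total space of a line bundle on $\mathcal G$.

Theorem 2.3 gives a free rational curve on it, and a general deformation avoids any given subset of codimension two. Its projection is a non-constant map $c\colon\mathbb P^1\to\mathcal G$ with $c^*T_{\mathcal G}$ nef. Then $c^*T_{\mathcal E}$ and $c^*T_{\mathcal Y}(-\log\mathcal E)$ are nef, being successive extensions of $c^*T_{\mathcal G}$ and trivial bundles. Put
$$M_j=d=-\deg c^*\mathcal E>0.$$
Deformations of $c$ pass through a general point of $E$, so we may assume that $c$ passes through the centre of $\gamma$.

Let $V$ be the blow-up of $\operatorname{Spec}\mathbb C[[s,t]]$ at the origin. Let $C$ be the exceptional curve and $T$ the strict transform of $\{s=0\}$. Map $C$ to $\mathcal Y$ by $c$, and $T$ by $\gamma$.

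Maps $\Phi$ to $\mathcal Y$ with $\Phi^*\mathcal E=dC$ are the sections of a smooth stack over $V$ with relative tangent bundle $T_{\mathcal Y}(-\log\mathcal E)$. Locally this stack is defined by $\zeta=\eta\xi^d$, where $\zeta$ and $\xi$ define $\mathcal E$ and $C$, and $\eta$ is an invertible variable. Since $c^*\mathcal O(\mathcal E)\cong\mathcal O(dC)|_C$, the maps $c$ and $\gamma$ give a section over $C+T$.

The obstruction to extending it from $iC+T$ to $(i+1)C+T$ lies in
$$H^1\bigl(\mathbb P^1,c^*T_{\mathcal Y}(-\log\mathcal E)\otimes\mathcal O(i-1)\bigr)=0.$$
We obtain a map from the completion of $V$ along $C$. As $X$ is affine, it induces $\Phi\colon\operatorname{Spec}\mathbb C[[s,t]]\to X$ extending $\gamma$.

The generic fibre of $\Phi$ misses $E$ and meets only one component of the snc divisor at each point. Its contact orders with $E'$ are divisible by $M'$. The last paragraph of Step 2 now completes the induction.

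**Step 4 (A degenerating annulus).** Choose $M>k$ divisible by $M_F$, and put $k'=M-k$. In the ring $\mathbb C[[s,a,b]]/(ab-s^M)$ consider
$$p=\frac{(a-s^{k'})^M}{a^{k'}}=\sum_{i\le k}(-1)^i\binom Mi s^{k'i}a^{k-i}+\sum_{i>k}(-1)^i\binom Mi s^{k(M-i)}b^{i-k}.$$
On the generic fibre, $p$ has a single zero, of order $M$. On the special fibre, $p=a^k\pm b^{k'}$.

Let $\gamma$ be an arc on $W$ meeting $F$ transversally at a general point, and take $\ell_0=M\operatorname{ord}_Fg$. Interpolating $\gamma\circ p$ gives a $\mathbb C[[s]]$-point of $\mathcal S_{\ell_0}$. Its generic point has type $M\operatorname{ord}_F$. Its special point has types $k\operatorname{ord}_F$ and $k'\operatorname{ord}_F$.

Call a point of $\mathcal S_\ell$ *good* if the following hold:

- $\sigma=0$ and $Q$ is supported at the node;
- it lies in the closure of a clean stratum;
- its types $v,v'$ satisfy $v(\Gamma)\equiv u(\Gamma)\equiv-v'(\Gamma)\bmod\mathbb Z$ for $\Gamma=R$ and $\Gamma=D$.

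On a clean stratum all orders of $R$ and $D$ are integers. So Step 3 and conservation show that our special point is good.

**Step 5 (The dimension count).** Take a good point $z\in\mathcal S_\ell$ with $\ell$ minimal. Let $\mathcal Z\ni z$ be the closure of a clean stratum. Let $\mathcal Z_0$ be a component of $\mathcal Z\cap\{\sigma=0\}$ through $z$. By (3.1) and Krull's principal ideal theorem, $\dim\mathcal Z_0=c_\ell-\rho$.

Let $z'\in\mathcal Z_0$. By conservation, the total orders of $R$ and $D$ on each branch are the same at $z'$ as at $z$. Since $z'\in\mathcal Z$, their orders at points other than the node are integers. So the congruences hold at the node for $z'$. In particular the node belongs to $Q$.

Choose a $\mathbb C[[s]]$-point through $z'$ with clean generic point, and discard the connected components of $Q$ that avoid the node. The result is a good point. By minimality of $\ell$, nothing was discarded. Thus every point of $\mathcal Z_0$ is good.

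Let $v,v'$ be the types at a general point of $\mathcal Z_0$. Conservation gives $v(R)+v'(R)=\rho$. By (3.2),
$$c_\ell-\rho\le c_\ell+n-A(v)-A(v')-\rho.$$
This is the required inequality. The congruences follow because $A(v)\equiv-v(R)\bmod\mathbb Z$. ∎

## 4. Proof of a finiteness theorem for small log discrepancies

We first bound the number of cycles that a bimeromorphic map can remove. Cohomology has rational coefficients.

**Lemma 4.1.**

1. *Let $S\dashrightarrow S'$ be a bimeromorphic map of normal compact varieties that contracts $k$ prime divisors and extracts $k'$. Then $k-k'\le b_2(\widetilde S)$ for any resolution $\widetilde S$ of $S$.*
2. *Let $(Y,\Delta)$ and $(Y',\Delta')$ be compact terminal pairs with a common smooth Zariski open set $U$ whose complements have codimension at least two. Let $k,k'$ be the numbers of components of codimension two of the complements. Let $s'$ be the number of divisors with $A\le2$ centred in $\operatorname{Sing}Y'$. Then $k-k'\le b_4(Y_{\rm reg})+s'$.*

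*Proof.* (1) Take a resolution $\widehat S$ that dominates $\widetilde S$ and is projective over $S'$. If it has $e$ exceptional divisors over $S$ and $e'$ over $S'$, then $k-k'=e'-e$. By the negativity lemma, the $e'$ divisors are independent in $H^2(\widehat S)$. Hence $e'\le b_2(\widehat S)\le b_2(\widetilde S)+e$.

(2) Put $V=Y_{\rm reg}$ and $V'=Y'_{\rm reg}$. Their complements have codimension at least three. For a Zariski open subset $O$ of a compact manifold $\overline O$, put
$$h(O)=\dim\operatorname{coker}\bigl(H^3(\overline O)\to H^3(O)\bigr).$$
This is unchanged by modifications of $\overline O$ outside $O$, because a class and its direct image have the same restriction to $O$. The Gysin sequence
$$0\to H^3(V)\to H^3(U)\to\mathbb Q^k\to H^4(V)$$
and its analogue for $V'$ give $k-b_4(V)\le h(U)\le h(V')+k'$. It remains to show that $h(V')\le s'$.

Let $\mu\colon W\to Y'$ be a projective resolution that is an isomorphism over $V'$ and has snc exceptional divisor. Remove a closed analytic subset of codimension at least four from $Y'$ to obtain $Y^\circ$. We arrange that $\Sigma=\operatorname{Sing}Y^\circ$ is smooth of pure codimension three, that $Y^\circ$ is topologically locally trivial along it, and that the exceptional strata are smooth over it.

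Let $j\colon V'\to Y^\circ$ be the inclusion. The intersection complex of $Y^\circ$ is $\tau_{\le2}Rj_*\mathbb Q$, and $IH^3(Y')=IH^3(Y^\circ)$. So the sequence
$$IH^3(Y')\to H^3(V')\to H^0(\Sigma,R^3j_*\mathbb Q)$$
is exact. By the decomposition theorem for projective morphisms [Sa], the first map factors through $H^3(W)$. The transversal link has real dimension five, so $R^3j_*\mathbb Q|_\Sigma$ is dual to $\mathcal L=R^2j_*\mathbb Q|_\Sigma$. Thus $h(V')\le\dim H^0(\Sigma,\mathcal L^\vee)$.

The decomposition theorem also shows that $R^2\mu_*\mathbb Q\to\mathcal L$ is surjective. Since the singularities are rational, the stalks of $R^2\mu_*\mathbb Q$ are spanned by line bundles. Such a class is determined by its numerical classes on the components of the fibre. Hence the monodromy is finite, and $\dim H^0(\mathcal L^\vee)=\dim H^0(\mathcal L)$.

Moreover, $\mathcal L_p$ is the analytic local class group at $p$, tensored with $\mathbb Q$. Surjectivity has just been shown. Injectivity follows from $R^1j_*\mathcal O=0$, which holds because $Y^\circ$ is Cohen–Macaulay and $\Sigma$ has codimension three.

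A section of $\mathcal L$ therefore determines local Weil divisors $D$, up to positive multiples and Cartier divisors. The small modifications $\operatorname{Proj}\bigoplus_i\mathcal O(iD)$ glue. Doing this successively for a basis of $H^0(\mathcal L)$ gives a small modification $Y''\to Y^\circ$ on which all these classes are locally $\mathbb Q$-Cartier.

Each component of the exceptional locus that dominates a component of $\Sigma$ has codimension two. It defines a linear form on $H^0(\mathcal L)$, namely the degree on a curve in its general fibre. A class on which all these forms vanish is $\mathbb Q$-Cartier at general points of $\Sigma$, so it is zero. Hence there are at least $\dim H^0(\mathcal L)$ such components.

The crepant pair on $Y''$ is terminal, so $Y''$ is smooth in codimension two. Blowing up these components gives distinct divisors with $A\le2$ centred in $\Sigma$. By (2.1) they are monomial on a log resolution of $(Y',\Delta')$, so they extend to divisors over $Y'$. Therefore $\dim H^0(\mathcal L)\le s'$. ∎

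From now on, $(X_i,B_i)_{i\ge0}$ is an infinite sequence of flips of compact klt pairs, and $A_i$ is the log discrepancy for $(X_i,B_i)$.

**Theorem 4.2 (Finiteness theorem, announced as Theorem 4.1 in the introduction).** *In any dimension, there are $\tau>2$ and a finite set $\Lambda\subset\mathbb R$ with the following property. For every $\delta>0$ there are an index $i_0$ and a finite set $\mathcal F$ of divisors such that, for each $F\notin\mathcal F$ with $A_{i_0}(F)\le\tau$, some $\lambda\in\Lambda$ satisfies $|A_i(F)-\lambda|<\delta$ for all $i\ge i_0$.*

*Proof.* We give each divisor a weight that cannot increase under flips, and bound the total loss of weight.

**Step 1 (The weights).** The exceptional divisors with $A_i\le1$ form a decreasing sequence of finite sets. We may assume that it is constant. Then the terminalizations $(Y_i,\sum_jd_j^{(i)}S_j)$ are isomorphic in codimension one. Here the $S_j$ are the components of $B_0$ and the extracted divisors. Let $d_j$ be the limit of the non-increasing sequence $d_j^{(i)}$.

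Using (2.1), choose $0<\varepsilon<1/2$ such that:

- $\varepsilon<1-d_j^{(0)}$ for all $j$;
- $A_0(F)>1+\varepsilon$ for all $F$ exceptional over $Y_0$;
- no number $1+k(1-d_j)$ with $k\in\mathbb Z_{\ge1}$ lies in $(2,2+2\varepsilon]$.

Put $\tau=2+\varepsilon/2$. Let $\Lambda$ consist of $1$ and the numbers in $(0,2]$ of the form $1+k(1-d_j)$ or $2-\sum n_jd_j$, with $n_j\in\mathbb Z_{\ge0}$. This set is finite.

We may assume that $\delta$ is small. Take a continuous function $w$ that equals $2+\varepsilon-\lambda$ on $[\lambda-\delta/2,\lambda+\delta/2]$ for each $\lambda\in\Lambda$, vanishes on $[2+\varepsilon,\infty)$, and is strictly decreasing elsewhere. The *weight* of $F$ at time $i$ is $w(A_i(F))$. Choose $i_0$ so that
$$w\bigl(1+k(1-d_j^{(i)})\bigr)=w\bigl(1+k(1-d_j)\bigr)$$
for all $j$, all $k\ge1$ and all $i\ge i_0$. Put
$$c_j=\sum_{k\ge1}w\bigl(1+k(1-d_j)\bigr)-\varepsilon=d_j+\sum_{k\ge2}w\bigl(1+k(1-d_j)\bigr).$$

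**Step 2 (The weight over a subvariety).** Fix $i\ge i_0$. Call a subvariety $Z\subset Y_i$ of codimension two *ordinary* if $\sum S_j$ is smooth or empty at its general point. Only finitely many are not ordinary.

Let $F$ be exceptional over $Y_i$, of positive weight, and not monomial on a given log resolution. By (2.1), $A_i(\operatorname{ord}_F^\flat)<1+\varepsilon$. So its centre lies on no exceptional component and on at most one other component. By the lower bound following (2.1), the centre is an ordinary subvariety. Thus only finitely many exceptional divisors of positive weight have any other kind of centre.

For $Z$ of codimension two, let $\nu_j(Z)$ be the number of prime divisors over $Z$ on the normalization of $S_j$. We claim that
$$\sum_{F\text{ with centre }Z}w(A_i(F))\ \ge\ \varepsilon+\sum_jc_j\nu_j(Z),\tag{4.1}$$
with equality if $Z$ is ordinary.

If $Z$ lies on no $S_j$, only its blow-up contributes, with weight $\varepsilon$. If $Z$ is ordinary and lies on $S_j$, the contributing divisors are obtained by blowing up $Z$ and then, repeatedly, the intersection of the newest divisor with $S_j$. Their log discrepancies are $1+k(1-d_j^{(i)})$. This gives equality.

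In general, the blow-up of $Z$ has log discrepancy at most $2-\sum\nu_j(Z)d_j$, so its weight is at least $\varepsilon+\sum\nu_j(Z)d_j$. The terms of $c_j$ with $k\ge2$ vanish unless $d_j\ge1/2$. The boundary has multiplicity less than one along $Z$, so at most one such $S_j$ contains $Z$, and it is generically smooth there. The successive blow-ups along it supply these terms. This proves (4.1).

**Step 3 (The total loss).** Let $U$ be a common smooth Zariski open subset of $Y=Y_{i_0}$ and $Y'=Y_i$, with complements of codimension at least two, on which $\sum S_j$ is smooth. Exceptional divisors whose centres meet $U$ have the same weight at both times. Only finitely many of the others have positive weight.

Let $k,k',s'$ be as in Lemma 4.1(2). Let $k_j,k_j'$ count the prime divisors outside $U$ on the two normalizations of $S_j$. Each divisor counted by $s'$ has weight at least $\varepsilon$ and a centre of codimension at least three. By (4.1),
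$$\sum_{F\text{ exceptional}}\bigl(w(A_{i_0}(F))-w(A_i(F))\bigr)\le C_0+\varepsilon(k-k'-s')+\sum_jc_j(k_j-k_j').$$
Here $C_0$ is the total weight at time $i_0$ of the exceptional divisors whose centres are not ordinary. By Lemma 4.1, the right side is bounded independently of $i$.

All but finitely many exceptional $F$ with $A_{i_0}(F)\le\tau$ have an ordinary centre. For these, $A_{i_0}(F)$ is within $\delta/2$ of some $\lambda\in\Lambda$. If later $A_i(F)\ge\lambda+\delta$, then $F$ has lost weight at least $w(\lambda)-w(\lambda+\delta)>0$. So only finitely many do this.

Let $\mathcal F$ consist of these two finite sets and the $S_j$. The remaining prime divisors of $Y$ have log discrepancy $1$ at all times. ∎

## 5. Proof of results related to the termination conjecture

We keep the sequence $(X_i,B_i)$ and now assume that its dimension is at most five.

**Proposition 5.1.** *There is an integer $r>0$ such that $rA_i(F)\in\mathbb Z$ for all $F$ and all large $i$.*

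*Proof.* Take $\tau$ and $\Lambda$ from Theorem 4.2. Choose $m$ with $mB_0$ integral, and an integer $K$ with $KA_0(F)>\tau$ for all $F$. Write $\|t\|$ for the distance from $t$ to $\mathbb Z$.

Choose $0<\eta<\min\{\tau-2,1/4\}$ so that each $\|mk\lambda\|$, for $1\le k\le K$ and $\lambda\in\Lambda$, is either zero or larger than $2(m+1)\eta$. Cover $(\mathbb R/\mathbb Z)^2$ by $N$ squares of side $\eta$. Apply Theorem 4.2 with $\delta$ so small that
$$mK\delta<\min\{1/(4N),(m+1)\eta\},$$
and obtain $i_0$ and $\mathcal F$.

Fix $i\ge i_0$ and a divisor $F$. Let $q$ be the order of $mA_i(F)$ in $\mathbb Q/\mathbb Z$. We bound $q$.

Let $X\to X_i$ be the small modification defined by the canonical algebra. Then $K_X$ is $\mathbb Q$-Cartier, and so is the transform $D$ of $mB_i$. We have $A_i(v)=A_X(v)-v(D)/m$.

Let $H\subset(\mathbb R/\mathbb Z)^2$ be the finite group generated by $(A_X(F),\operatorname{ord}_FD)$. The character $\chi(\beta_0,\beta_1)=m\beta_0-\beta_1$ takes $q$ values on $H$. So it takes at least $q/N$ values on the elements in one of the squares. Subtract one such element from the others. At most $q/(2N)+1$ values of $\chi$ have norm less than $1/(4N)$. We obtain at least $q/(2N)-1$ elements $\beta\in H$ with distinct $\chi(\beta)$ and
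$$\|\beta_0\|\le\eta,\qquad\frac1{4N}\le\|\chi(\beta)\|\le(m+1)\eta.\tag{5.1}$$

Each $\beta$ is the class of a multiple of $\operatorname{ord}_F$. Theorem 3.1 gives $v,v'$ with classes $\pm\beta$ and $A_X(v)+A_X(v')\le5$. Both log discrepancies are within $\eta$ of an integer, and $2(3-\eta)>5$. Hence one of them is at most $2+\eta$.

Write that valuation as $k\operatorname{ord}_G$. Then
$$kA_i(G)\le\tau,\qquad mkA_i(G)\equiv\pm\chi(\beta)\pmod{\mathbb Z},$$
and so $1\le k\le K$. If $G\notin\mathcal F$, then $mkA_i(G)$ is within $mK\delta$ of some $mk\lambda$. This contradicts (5.1), whether or not $mk\lambda$ is an integer. So $G\in\mathcal F$.

It follows that $q/(2N)-1\le2K\,\#\mathcal F$. This bound is independent of $i$ and $F$. ∎

A subvariety of a non-Kähler space can be homologous to zero. The next lemma excludes this where we need it.

**Lemma 5.2.** *Let $X\xrightarrow{\pi}S\xleftarrow{\pi^+}X^+$ be a flip, with flipping locus $Z^-$, flipped locus $Z^+$ and $\dim\Sigma\le1$. Let $T\subset X$ and $T^+\subset X^+$ be closed analytic subsets that agree outside these loci. Let $Z\subset T\cap Z^-$ be a subvariety of dimension $d>\dim(T^+\cap Z^+)$. Then $[Z]\ne0$ in $H_{2d}(T,\mathbb Q)$.*

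*Proof.* Put $U=T\setminus Z^-=T^+\setminus Z^+$ and $e=\dim\pi(Z)$. Suppose that $[Z]=0$. Then there is a Borel–Moore class $c\in H^{BM}_{2d+1}(U)$ whose boundary in $H_{2d}(T\cap Z^-)$ is $[Z]$. Its boundary in $H_{2d}(T^+\cap Z^+)$ vanishes, since this group is zero.

Let $\theta=c_1(K_X+B)$. Its restriction to $U$ also extends to $T^+$, as $c_1(K_{X^+}+B^+)$. Push $\theta^{d-e}\cap c$ forward to $S\setminus\Sigma$ and take its boundary in $H_{2e}(\Sigma)$.

Computed through $T^+$, this boundary is zero. Computed through $T$, it is $\pi_*(\theta^{d-e}\cap[Z])$. This is a non-zero multiple of $[\pi(Z)]$, because $-\theta$ is $\pi$-ample. Finally, $\pi(Z)$ is a point or a one-dimensional component of the compact space $\Sigma$, so its class is non-zero. This is a contradiction. ∎

**Theorem 5.3.** *There is no infinite sequence of flips of compact klt pairs of dimension at most five.*

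*Proof.* Suppose that $(X_i,B_i)$ is such a sequence. Let $Z_i^-\subset X_i$ and $Z_i^+\subset X_{i+1}$ be the flipping and flipped loci. By Proposition 5.1, we may assume that all log discrepancies lie in $\frac1r\mathbb Z$.

**Step 1 (The loci have codimension at least three).** Apply Theorem 4.2 with $\delta<1/(2r)$. For $F\notin\mathcal F$ with $A_{i_0}(F)\le\tau$, the value $A_i(F)$ is constant for $i\ge i_0$. For each $F\in\mathcal F$, it is eventually constant or eventually larger than $2$. So, after discarding finitely many flips, no log discrepancy at most $2$ changes.

By Corollary 2.5, a subvariety of codimension two is the centre of a divisor with log discrepancy at most $2$. Hence $Z_i^-$ and $Z_i^+$ have codimension at least three. Thus $\dim Z_i^-\le2$, and its image under the flipping contraction has dimension at most one.

**Step 2 (Shokurov's argument).** Let $\alpha_i$ be the least $A_i(F)$ among divisors centred in $Z_i^-$. By Corollary 2.5 we have $\alpha_i\le5$, so $\alpha_i$ takes finitely many values. Let $\alpha$ be the least value taken infinitely often. We may assume that $\alpha_i\ge\alpha$ for all $i$.

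Choose $d$ such that, for infinitely many $i$, the locus $Z_i^-$ contains a $d$-dimensional subvariety $Z$ with $a(Z)=\alpha$. Put
$$T_i=\{x\in X_i:\operatorname{mld}(x)\le\alpha+d\}.$$
These sets are closed and analytic, and $T_i\setminus Z_i^-=T_{i+1}\setminus Z_i^+$. Call this common set $U_i$.

We claim that $\dim(T_{i+1}\cap Z_i^+)<d$. Otherwise (2.2) gives a divisor $F$ centred in $Z_i^+$ with $A_{i+1}(F)\le\alpha$. Then $F$ is centred in $Z_i^-$ and $A_i(F)<\alpha$, which is impossible.

Let $C_i\subset H_{2d}(T_i,\mathbb Q)$ be the span of the classes of $d$-dimensional subvarieties. Taking strict transforms shows that $C_i$ and $C_{i+1}$ have the same image in $H_{2d}^{BM}(U_i)$. By the claim, the map from $C_{i+1}$ is injective. Hence $\dim C_{i+1}\le\dim C_i$.

For infinitely many $i$, the set $T_i\cap Z_i^-$ contains a $d$-dimensional subvariety. Its class restricts to zero on $U_i$, and it is non-zero by Lemma 5.2. So $\dim C_i$ drops infinitely often, which is impossible. ∎

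**Corollary 5.4.** *Every sequence of flips and divisorial contractions starting from a compact klt pair of dimension at most five is finite.*

*Proof.* No step extracts a divisor, so Lemma 4.1(1) bounds the number of divisorial contractions. Apply Theorem 5.3 after the last one. ∎

**Remark 5.5.** The dimension enters in Proposition 5.1 and in Step 1 of Theorem 5.3. In dimension six, the argument of Proposition 5.1 produces log discrepancies near $3$, which Theorem 4.2 does not control.
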